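\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\def\W{\mathcal W}
\def\D{\mathcal D}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\L{\mathrm L}
\def\eps{\varepsilon}
\def\d{\,\mathrm{d}}
\def\e{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\one{\mathbf 1}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Ran}{Ran}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Strichartz estimates without loss and critical wellposedness\\ for the 2d Anderson-Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional Hermite operator with a renormalized white noise potential almost surely satisfies Strichartz estimates with no loss of derivative. It follows that the associated Gross-Pitaevskii equation is locally wellposed at the scaling-critical regularity. The cubic equation is globally wellposed in $\L^2$, for all data in the defocusing case and below the mass of the ground state in the focusing case. The proof rests on a resolvent estimate which is uniform in the energy and comes from sharp bounds on Gaussian matrices. Randomness is needed: for deterministic potentials of regularity $-1-\kappa$, we show that the optimal loss in $\L^p_t\L^r_x$ is $(1+\kappa)/p$.
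\end{abstract}

\section{Introduction}

We study on $\R^2$ the Cauchy problem
\begin{equation}\label{AGP}
\begin{cases}\ii\partial_t u+\wick{H+\xi}\,u+\lambda|u|^{2\gamma}u=0,\\ u(0)=u_0,\end{cases}
\end{equation}
where $H=\Delta-|x|^2$, $\xi$ is a real spatial white noise, $\lambda\in\R$ and $\gamma\in\N^*$. It models a trapped condensate in a disordered medium.

The renormalized operator is due to Mackowiak \cite{M1,M2}, who used the exponential transform of \cite{HL,DW}. Let $\W^{\sigma,r}$ be the Sobolev spaces associated to $-H$. An \emph{enhanced noise} is a real pair $\Xi=(Y,Z)$ such that
\begin{equation}\label{Xi}
\Xi\in\W^{1-s,q}\times\W^{-s,q},\qquad s>0,\qquad s+\tfrac2q<\kappa<\tfrac12 ,
\end{equation}
and the corresponding potential is $\xi=-HY$. This is the class considered in \cite{M2}. Set $\rho=\e^Y$ and $\D^{\alpha,r}=\rho\W^{\alpha,r}$, with $|\rho v|_{\D^{\alpha,r}}=|v|_{\W^{\alpha,r}}$. Then $-\wick{H+\xi}$ is the self-adjoint operator associated to the form
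\begin{equation}\label{form}
\rho v\in\D^{1,2}\longmapsto\int_{\R^2}\big(|\nabla v|^2+|x|^2(1-Y)|v|^2\big)\rho^2\d x-\langle Z,|v|^2\rho^2\rangle .
\end{equation}
For the white noise, $Z$ is the Wick square $\wick{|\nabla Y|^2}$, and almost surely \eqref{Xi} holds for every $\kappa\in(0,\frac12)$, with suitable $s$ and $q$.

Call $(p,r)$ \emph{admissible} if $\frac1p+\frac1r=\frac12$ and $2\le r<\infty$. Theorem 1.1 of \cite{M2} states that, for $0\le\alpha<1-2\kappa$ and $\eps>0$,
\begin{equation}\label{old}
|\e^{\ii t\wick{H+\xi}}u|_{\L^p_{(-T,T)}\D^{\alpha,r}}\lesssim|u|_{\D^{\alpha+\frac1p+\kappa+\eps,2}} .
\end{equation}
For the white noise, this gives local wellposedness of \eqref{AGP} in $\W^{\alpha,2}$ when $1-\frac1{2\gamma}<\alpha<1$. Global solutions are obtained in \cite{M1,M2} for data in the energy space $\D^{1,2}$ or smoother, with a noise-dependent bound on the mass in the focusing cubic case. The loss $\frac1p$ is that of Burq, G\'erard and Tzvetkov \cite{BGT} on compact manifolds. It also appears in the estimates of Mouzard and Zachhuber \cite{MZ1} for $\Delta+\xi$ on compact surfaces. On $\R^2$ without confinement, Strichartz estimates with losses were used in \cite{DLTV}, and the recent work \cite{MZ2} reaches the same threshold $1-\frac1{2\gamma}$.

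In these works randomness serves to construct the enhanced noise, and the dispersive analysis is deterministic. We use the randomness in the dispersive analysis too, and this removes the loss entirely.

\begin{theo}[Strichartz estimates without loss]\label{Th1}
Let $\xi$ be the white noise. Almost surely, for all $\theta\in(0,\frac12)$, all admissible $(p,r)$, all $\alpha\in[0,2)$ and all $T>0$, there exists $C>0$ such that
\begin{align}
\big\|\e^{\ii t\wick{H+\xi}}-\e^{\ii tH}\big\|_{\L^2\to\L^2}&\le C|t|^\theta &&\text{for all }t\in\R,\label{holder}\\
|\e^{\ii t\wick{H+\xi}}u|_{\L^p_{(-T,T)}\D^{\alpha,r}}&\le C|u|_{\D^{\alpha,2}}&&\text{for all }u\in\D^{\alpha,2}.\label{lossless}
\end{align}
\end{theo}

For $\alpha<1$ one has $\D^{\alpha,r}=\W^{\alpha,r}$, so \eqref{lossless} is exactly the estimate known for $\e^{\ii tH}$. No argument using only \eqref{Xi} can prove it. Indeed, our second result improves \eqref{old} under its own hypotheses and identifies the optimal loss in that class.

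\begin{theo}[Optimal loss for general enhanced noises]\label{Th2}
Let $\kappa\in(0,\frac12)$, $T>0$ and let $(p,r)$ be admissible.
\begin{enumerate}
\item If $\Xi$ satisfies \eqref{Xi} and $0\le\alpha\le2-\kappa-\frac{1+\kappa}p$, then
$$|\e^{\ii t\wick{H+\xi}}u|_{\L^p_{(-T,T)}\D^{\alpha,r}}\lesssim|u|_{\D^{\alpha+\frac{1+\kappa}p,2}}.$$
\item If $0\le\sigma<\frac{1+\kappa}p$, there exists $\Xi$ satisfying \eqref{Xi} such that $\e^{\ii t\wick{H+\xi}}$ is not bounded from $\D^{\sigma,2}$ to $\L^p_{(-T,T)}\L^r$.
\end{enumerate}
\end{theo}

Theorem \ref{Th1} brings the Cauchy theory down to the scaling-critical regularity $1-\frac1\gamma$, endpoint included. Let $\mathcal Q$ be the positive radial $\mathrm H^1$ solution of $\Delta\mathcal Q-\mathcal Q+\mathcal Q^3=0$.

\begin{theo}[Critical wellposedness]\label{Th3}
Let $\xi$ be the white noise. Almost surely, the following holds for all $\lambda\in\R$, $\gamma\in\N^*$, $\alpha\in[1-\frac1\gamma,1)$ and $u_0\in\W^{\alpha,2}$. Let $(p,r)$ be the admissible pair with $p=2\gamma+1$.
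\begin{enumerate}
\item Equation \eqref{AGP} has a unique maximal mild solution
$$u\in\mathcal C([0,T_+),\W^{\alpha,2})\cap\L^p_{loc}([0,T_+),\W^{\alpha,r}).$$
Its $\L^2$ norm is conserved, and it depends continuously on $u_0$ on compact subintervals. If $T_+<\infty$, then $|u|_{\L^p_{(0,T_+)}\L^{2\gamma p}}=\infty$. If $\alpha>1-\frac1\gamma$, then $T_+\ge c(1+|u_0|_{\W^{\alpha,2}})^{-C}$ with $c,C>0$ independent of $u_0$.
\item If $\gamma=1$ and $\lambda|u_0|_{\L^2}^2<|\mathcal Q|_{\L^2}^2$, then $T_+=\infty$.
\end{enumerate}
\end{theo}

In particular, the defocusing cubic equation is globally wellposed in $\L^2(\R^2)$. In the focusing case the mass threshold is that of the equation without noise. We do not address blow-up above this threshold, nor global existence for $\gamma\ge2$. Negative times follow by complex conjugation.

The core of the paper is Proposition \ref{res}, which compares the resolvents of $\wick{H+\xi}$ and $H$ uniformly in the real part of the spectral parameter. We decompose $\L^2$ dyadically according to the distance to a given energy $E$. A triangular factorization, similar in spirit to the paracontrolled ansatz \cite{GIP,AC}, reduces the problem to random matrices which are linear or quadratic in $\xi$. The use of the noncommutative Khintchine inequality to compare a random Schr\"odinger propagator with the free one is due to Black, Drogin and Hern\'andez \cite{BDH}, in the weak coupling regime; see also \cite{CMS} for randomized spectral cluster bounds. Here that inequality costs a power of $\log E$, which would still be a loss. We remove it with the theorem of Bandeira, Boedihardjo and van Handel \cite{BBvH}, applied after a spectral splitting of the covariance. This is done in Section \ref{Sec:op}.

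In Section \ref{Sec:AGP} we deduce \eqref{holder}, and then \eqref{lossless} by the step function argument behind the embedding $V^q\subset U^p$, $q<p$ (see \cite{HHK}). The first part of Theorem \ref{Th2} uses the time splitting of \cite{BGT}. Global existence follows from \eqref{holder} by a perturbation of Dodson's theorems \cite{D1,D2}.

\subsection*{Notations and conventions}
\begin{itemize}
\item We set $A_0=-H$ and $A=-\wick{H+\xi}$. Both are bounded from below; this sign is opposite to that of the operator called $A$ in \cite{M2}.
\item $|\cdot|_X$ is the norm of a function space $X$, $\|\cdot\|$ is the operator norm between Hilbert spaces (by default on $\L^2$), and $\|\cdot\|_{2\to r}$ is the operator norm into $\L^r$. For a random operator, $\|X\|_{(p)}=(\E\|X\|^p)^{1/p}$.
\item Functions are identified with multiplication operators, and $B(x,y)$ is the kernel of an operator $B$.
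\item From Section \ref{Sec:det} to the end of Section \ref{Sec:op}, and in the appendix, implicit constants are deterministic and depend at most on $\theta$. Elsewhere they may depend on $\Xi$ and on the exponents.
\end{itemize}

\section{Preliminaries}

\subsection{Hermite-Sobolev spaces}

For $\sigma\in\R$ and $1<r<\infty$, let $|u|_{\W^{\sigma,r}}=|A_0^{\sigma/2}u|_{\L^r}$. We use the following facts freely (see \cite[Section 2.1]{M2}). The dual of $\W^{\sigma,r}$ is $\W^{-\sigma,r'}$. The operators $\partial_j$ and $x_j$ lower $\sigma$ by one. The usual Sobolev embeddings hold. For $\sigma\ge0$ one has $|u|_{\W^{\sigma,r}}\approx|u|_{\mathrm H^{\sigma,r}}+|\langle x\rangle^\sigma u|_{\L^r}$, so the Kato-Ponce inequality gives
\begin{equation}\label{KP}
|fg|_{\W^{\sigma,r}}\lesssim|f|_{\W^{\sigma,r_1}}|g|_{\L^{r_2}}+|f|_{\L^{r_3}}|g|_{\W^{\sigma,r_4}},\qquad \tfrac1r=\tfrac1{r_1}+\tfrac1{r_2}=\tfrac1{r_3}+\tfrac1{r_4},
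\end{equation}
for $r_1,r_4\in(1,\infty)$ and $r_2,r_3\in(1,\infty]$.

Fix $\chi\in\mathcal C_c^\infty(\R)$ equal to $1$ on $[0,1]$. For dyadic $M\ge1$ let $S_M=\chi(A_0/M^2)$, $\Psi_1=S_1$ and $\Psi_{2M}=S_{2M}-S_M$. The multiplier theorem for Hermite expansions \cite[Chapter 4]{Th} gives, for $\beta\ge0$, $\mu\ge1$ and $0\le t\le2$,
\begin{gather}
|\Psi_Mf|_{\L^r}+|(1-S_M)f|_{\L^r}\lesssim M^{-\beta}|f|_{\W^{\beta,r}},\qquad
|(A_0+\mu)^{-1}f|_{\W^{\sigma+t,r}}\lesssim\mu^{\frac t2-1}|f|_{\W^{\sigma,r}},\label{mult}\\
|f|_{\W^{\beta,r}}^2\lesssim\sum_MM^{2\beta}|\Psi_Mf|_{\L^r}^2\qquad(2\le r<\infty).\label{LP}
\end{gather}
For admissible pairs we have the classical estimate (see e.g.\ \cite[Section 2]{KT})
\begin{equation}\label{Str0}
|\e^{-\ii tA_0}u|_{\L^p_{(0,1)}\L^r}\lesssim|u|_{\L^2}.
\end{equation}

\subsection{Spectral projectors}

The eigenvalues of $A_0$ are $\mu_n=2n+2$, $n\in\N$. The corresponding projectors $P_n$ have rank $n+1$ and real kernels. Mehler's formula gives
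\begin{equation}\label{mehler}
\sum_n\e^{-t\mu_n}P_n(x,x)=\frac{\e^{-|x|^2\tanh t}}{2\pi\sinh2t},\qquad\operatorname{Re}t>0 .
\end{equation}
By Koch and Tataru \cite[Corollary 3.2]{KT},
\begin{equation}\label{KTb}
\|P_n\|_{2\to\infty}\lesssim1,\qquad\|P_n\|_{2\to4}\lesssim\mu_n^{-1/12}.
\end{equation}
In particular $|P_n(x,y)|\lesssim1$.

\begin{lemme}\label{noncon}
If $u\in\Ran P_n$ and $\delta\ge\mu_n^{-2/3}$, then
$$|u|_{\L^2(|x|^2\le\delta\mu_n)}+|u|_{\L^2(|x|^2\ge(1-\delta)\mu_n)}\lesssim\delta^{1/4}|u|_{\L^2}.$$
\end{lemme}

\begin{proof}
We may assume that $\delta$ is small. The bound on the second term is the $\L^2$ case of \cite[Theorem 3]{KT}, summed over dyadic layers. For the first, write $u=\sum_ku_kh_k(x_1)h_{n-k}(x_2)$ with the one-dimensional Hermite functions. By symmetry and the triangle inequality, we may assume that only indices $k\ge n/2$ occur. Since $|h_k(t)|\lesssim k^{-1/4}$ for $t^2\le k$ \cite[Section 1.5]{Th}, orthogonality in $x_2$ bounds the mass of $u$ in the strip $x_1^2\le\delta\mu_n$ by $C\delta^{1/2}\sum|u_k|^2$.
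\end{proof}

\subsection{Gaussian matrices}

Let $X=\sum_ig_iX_i$, where the $g_i$ are independent standard real Gaussians and the $X_i$ are complex matrices with at most $d$ rows and columns. Set
$$\sigma(X)^2=\max\Big(\Big\|\sum X_i^*X_i\Big\|,\Big\|\sum X_iX_i^*\Big\|\Big),\qquad v(X)=\sup_{\sum|a_i|^2\le1}\Big\|\sum a_iX_i\Big\|_{\mathrm{HS}} .$$
For $p\ge\max(2,\log d)$ one has, with universal constants,
\begin{align}
\|X\|_{(p)}&\lesssim p^{1/2}\sigma(X),\label{NCK}\\
\|X\|_{(p)}&\lesssim\sigma(X)+p^{3/2}v(X).\label{BBvH}
\end{align}
The first bound is the noncommutative Khintchine inequality. The second follows from \cite[Corollary 2.2 and Lemma 2.5]{BBvH}, which give, for $t\ge0$,
$$\mathbb P\big(\|X\|>2\sigma+C(v\sigma)^{1/2}(\log d)^{3/4}+Cvt\big)\le\e^{-t^2}.$$

\section{The operator and its resolvent}\label{Sec:op}

\subsection{Elliptic estimates and regularization}

Let $\Xi$ satisfy \eqref{Xi}. We take the following from \cite[Section 3 and (4.2)]{M2}. The functions $\rho^{\pm1}$ are bounded, and $\D^{\alpha,r}=\W^{\alpha,r}$ for $0\le\alpha\le1-\kappa$. The operator $A$ is self-adjoint, bounded from below and has compact resolvent. Moreover,
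\begin{gather}
|u|_{\D^{\alpha,2}}\approx|(1+|A|)^{\alpha/2}u|_{\L^2}\qquad(0\le\alpha\le2-\kappa),\label{equiv}\\
A(\rho v)=\rho(A_0-\mathcal P)v\quad\text{if }\rho v\in\mathrm D(A),\qquad\mathcal Pv=2\nabla Y\cdot\nabla v+xY\cdot xv+Zv .\label{gauge}
\end{gather}
When $Y$ and $Z$ are smooth, an integration by parts in \eqref{form} shows that $\mathcal C_c^\infty\subset\mathrm D(A)$ and
\begin{equation}\label{smooth}
Af=\big(A_0-\xi+|\nabla Y|^2-Z\big)f,\qquad f\in\mathcal C^\infty_c .
\end{equation}

Fix $r\in[2,\infty)$. By Sobolev embedding we may increase $q$, keeping $\kappa':=s+\frac2q<\kappa$ fixed, so that $q>r$. The coefficients $\nabla Y$, $xY$, $Z$ lie in $\W^{-s,q}$. Estimating the products of $\nabla v$, $xv$, $v$ with $\bar g$ in $\W^{s,q'}$ by \eqref{KP} and Sobolev embeddings, we get
\begin{equation}\label{tame}
|\langle\mathcal Pv,g\rangle|\lesssim|v|_{\W^{1+s,r}}|g|_{\W^{2/q,r'}}+|v|_{\W^{1+2/q,r}}|g|_{\W^{s,r'}},
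\end{equation}
with a constant proportional to the norm of $\Xi$. The same bound holds with $r$ replaced by $2$.

\begin{lemme}\label{ell}
For $\mu$ large enough, $0\le\beta\le2-\kappa$ and $f\in\L^2\cap\L^r$,
$$|(A+\mu)^{-1}f|_{\D^{\beta,r}}\lesssim\mu^{\frac\beta2-1}|f|_{\L^r}.$$
Moreover, $A$ depends continuously on $\Xi\in\W^{1-s,q}\times\W^{-s,q}$ in the norm resolvent sense.
\end{lemme}

\begin{proof}
By \eqref{equiv} and \eqref{gauge}, $v=\rho^{-1}(A+\mu)^{-1}f$ belongs to $\W^{1+\kappa,2}$ and solves
$$v=(A_0+\mu)^{-1}(\rho^{-1}f+\mathcal Pv).$$
By \eqref{tame}, $\mathcal P$ maps $\W^{1+\kappa,r}$ to $\W^{-\kappa,r}$. So \eqref{mult} shows that $(A_0+\mu)^{-1}\mathcal P$ has norm $O(\mu^{\kappa-1/2})$ on $\W^{1+\kappa,r}$, and likewise on $\W^{1+\kappa,2}$. For large $\mu$, $v$ is thus given by a Neumann series converging in both spaces, and $|v|_{\W^{1+\kappa,r}}\lesssim\mu^{(\kappa-1)/2}|f|_{\L^r}$. Inserting this in the equation gives
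$$|v|_{\W^{\beta,r}}\lesssim\big(\mu^{\frac\beta2-1}+\mu^{\frac{\beta+\kappa}2-1}\mu^{\frac{\kappa-1}2}\big)|f|_{\L^r}\lesssim\mu^{\frac\beta2-1}|f|_{\L^r}.$$
The Neumann series and $\rho^{\pm1}\in\L^\infty$ depend continuously on $\Xi$, which proves the last claim.
\end{proof}

In the rest of this section, $\xi$ is the white noise. For $0<\eps\le1$, define the Schwartz functions
$$\xi_\eps=\e^{-\eps A_0}\xi,\qquad Y_\eps=A_0^{-1}\xi_\eps,\qquad c_\eps=\E|\nabla Y_\eps|^2 .$$
By \eqref{smooth}, and since $\mathcal C_c^\infty$ is a core for $A_0$, the operator associated to $\Xi_\eps=(Y_\eps,|\nabla Y_\eps|^2-c_\eps)$ is $A_\eps=A_0-\xi_\eps+c_\eps$.

Let $\xi'$ be an independent copy of $\xi$ and $\E'$ the expectation in $\xi'$. The operator
$$\mathcal M_\eps F(\xi)=\E'F\big(\xi_\eps+(1-\e^{-2\eps A_0})^{1/2}\xi'\big)$$
is a contraction on $\L^p(\Omega;\mathcal X)$ for every separable Banach space $\mathcal X$. On linear and on centered quadratic expressions in $\xi$, it acts by replacing $\xi$ by $\xi_\eps$ and recentering.

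\begin{lemme}\label{approx}
There is a sequence $\eps_n\to0$ such that almost surely $A_{\eps_n}\to A$ in the norm resolvent sense.
\end{lemme}

\begin{proof}
In \cite{M1}, $\Xi$ is constructed as the almost sure limit in $\mathcal X=\W^{1-s,q}\times\W^{-s,q}$ of $\Xi^N=(Y^N,|\nabla Y^N|^2-\E|\nabla Y^N|^2)$, where $Y^N$ is a smooth spectral truncation of $Y$. These are Gaussian polynomials of degree two, so the convergence also holds in $\L^1(\Omega;\mathcal X)$. Letting $N\to\infty$ in $\mathcal M_\eps\Xi^N$ gives $\mathcal M_\eps\Xi=\Xi_\eps$. For fixed $N$, $\mathcal M_\eps\Xi^N\to\Xi^N$ as $\eps\to0$. Since $\mathcal M_\eps$ is a contraction, $\Xi_\eps\to\Xi$ in $\L^1(\Omega;\mathcal X)$. We conclude by Lemma \ref{ell}.
\end{proof}

\subsection{Comparison of resolvents}\label{Sec:det}

Let $E,J\in\N^*$ and set
$$\Lambda=2^J,\qquad z=E+\ii\Lambda,\qquad R=(A_0-z)^{-1}.$$
The goal of this section is the following estimate.

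\begin{prop}\label{res}
There is an almost surely finite random variable $K\ge1$ such that, almost surely, for all $\theta\in(\frac13,\frac12)$ and all $E,J\in\N^*$,
$$\|(A-z)^{-1}-(A_0-z)^{-1}\|\le C_\theta K\Lambda^{-1-\theta}.$$
\end{prop}

For $j\ge J$ let $Q_j=\one_{[2^j,2^{j+1})}(|A_0-z|)$, so that $\sum_{j\ge J}Q_j=1$. The indices $j,k,l$ are always at least $J$, and we write $m=\max(k,l)$. We begin with a deterministic criterion.

\begin{lemme}\label{det}
Let $\theta\in(\frac13,\frac12)$, $K\ge1$, and let $V,c$ be bounded self-adjoint operators such that
$$\|Q_kVQ_j\|\le K2^{(1-\theta)j}\quad(k\le j),\qquad\Big\|Q_k\Big(\sum_{j>m}VRQ_jV-c\Big)Q_l\Big\|\le K2^{m/4}\quad(\text{all }k,l).$$
Then $\|(A_0-V+c-z)^{-1}-R\|\lesssim K\Lambda^{-1-\theta}$.
\end{lemme}

\begin{proof}
Both resolvents have norm at most $\Lambda^{-1}$, so we may assume that $K\Lambda^{-\theta}$ is small. Compressing $V$ and $c$ to $\Ran Q_{\le n}$ changes the second expression by at most $2^{-n}\|V\|^2$, and the resolvents converge strongly as $n\to\infty$. Replacing $K$ by $2K$, we may therefore work in finite dimension.

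Write $V=V_-+V_0+V_+$ with $V_-=\sum_{j>k}Q_jVQ_k$, $V_0=\sum_jQ_jVQ_j$ and $V_+=V_-^*$. With $S=RV_-$ and $S'=V_+R$, one has
$$A_0-V+c-z=(1-S')(A_0-z)(1-S)-B,\qquad B=V_0+V_+RV_--c .$$
The block $Q_k(V_+RV_--c)Q_l$ is the one in the second assumption. Let $w=|A_0-z|^{1/3}$. Summing over blocks, we find
\begin{gather*}
\|S\|+\|S'\|+\|wSw^{-1}\|+\|w^{-1}S'w\|\lesssim K\sum_{j>k}2^{-\theta j}2^{\frac{j-k}3}\lesssim K\Lambda^{-\theta},\\
\|w^{-1}Bw^{-1}\|\lesssim K\sum_j2^{(\frac13-\theta)j}+K\sum_{k,l}2^{\frac m4-\frac{k+l}3}\lesssim K\Lambda^{\frac13-\theta}.
\end{gather*}
Hence $\mathcal G=(1-S)^{-1}R(1-S')^{-1}$ is well defined, and
$$\|\mathcal G-R\|\lesssim K\Lambda^{-1-\theta},\qquad\|w\mathcal Gw\|\lesssim\|wRw\|\le\Lambda^{-1/3}.$$
The Neumann series
$$w\big((A_0-V+c-z)^{-1}-\mathcal G\big)w=\sum_{n\ge1}\big(w\mathcal Gw\cdot w^{-1}Bw^{-1}\big)^nw\mathcal Gw$$
thus converges and has norm $O(K\Lambda^{-\theta-1/3})$. We conclude using $\|w^{-1}\|\le\Lambda^{-1/3}$.
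\end{proof}

\subsection{Stochastic estimates}

Set $N_j=E+2^j$ and $p_j=2\log N_j$. The rank of $Q_{\le j}$ is at most $N_j^2$. Each $Q_j$ is a sum of $O(2^j)$ projectors $P_n$, so \eqref{KTb} gives
\begin{equation}\label{Qinf}
\sup_xQ_j(x,x)=\|Q_j\|_{2\to\infty}^2\lesssim2^j .
\end{equation}
Call $j$ \emph{low} if $2^{30j}\le E$, and \emph{high} otherwise. If $j$ is high, then $p_j\lesssim j$. If $j$ is low and $k\le j$, then every $P_n$ occurring in $Q_k$ has $\mu_n\approx E$, and \eqref{KTb} gives
\begin{equation}\label{Q4}
\|Q_k\|_{2\to4}\lesssim2^{j/2}E^{-1/12}.
\end{equation}
The point of the next lemma is that no factor $\log E$ appears.

\begin{lemme}\label{gauss}
Let $k\le j$, and let $M$ be a deterministic operator from a Hilbert space of dimension at most $N_j^2$ into $\Ran Q_j$. Then
\begin{equation}\label{g1}
\|Q_k\xi M\|_{(p_j)}\lesssim j^{1/2}\big(2^{k/2}\|M\|+\|M\|_{2\to\infty}\big).
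\end{equation}
Moreover, for deterministic $f\in\Ran Q_j$,
\begin{equation}\label{g2}
\big(\E|Q_k(\xi f)|_{\L^2}^{p_j}\big)^{1/p_j}\lesssim j^{1/2}2^{k/2}|f|_{\L^2}.
\end{equation}
\end{lemme}

\begin{proof}
Let $T$ be the finite rank operator with kernel $Q_k(x,y)Q_j(x,y)$. It is real, and $\langle Tf,f\rangle=\|Q_kfQ_j\|_{\mathrm{HS}}^2\ge0$. Choose a real orthonormal basis $(e_i)$ of $\L^2$ with $Te_i=t_ie_i$. Then
$$X:=Q_k\xi M=\sum_ig_iQ_ke_iM,\qquad g_i=\langle\xi,e_i\rangle,$$
and the terms with $t_i=0$ vanish. Parseval's identity gives
$$\sum_i|Q_k(e_if)|_{\L^2}^2=\int Q_k(x,x)|f|^2\d x,\qquad\sum_i|M^*(e_if)|^2=\int(MM^*)(x,x)|f|^2\d x .$$
By \eqref{Qinf}, $\sigma(X)\lesssim2^{k/2}\|M\|+\|M\|_{2\to\infty}$. If $M$ is a single vector $f$, we have instead $\sigma(X)^2\le\E|Q_k(\xi f)|_{\L^2}^2\lesssim2^k|f|_{\L^2}^2$. Both claims therefore follow from
\begin{equation}\label{g3}
\|X\|_{(p_j)}\lesssim j^{1/2}\big(\sigma(X)+\|M\|\big).
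\end{equation}
If $j$ is high, this follows from \eqref{NCK}.

Assume that $j$ is low, so that $p_j\lesssim\log E$. Let $\tau=E^{-1/24}$ and split $X=X_1+X_2$ according to whether $t_i\le\tau$ or $t_i>\tau$. We have $\sigma(X_1)\le\sigma(X)$. If $f=\sum_{t_i\le\tau}a_ie_i$ has norm one, then
$$\|Q_kfM\|_{\mathrm{HS}}^2\le\|M\|^2\langle Tf,f\rangle\le\tau\|M\|^2 .$$
So $v(X_1)\le E^{-1/48}\|M\|$, and \eqref{BBvH} gives $\|X_1\|_{(p_j)}\lesssim\sigma(X)+\|M\|$.

Next, $X_2=\tilde XM$ with $\tilde X=\sum_{t_i>\tau}g_iQ_ke_iQ_j$. As positive operators,
$$\sum_{t_i>\tau}e_iQ_je_i\le\tau^{-1}\sum_it_ie_iQ_je_i ,$$
and the last sum has kernel $Q_k(x,y)Q_j(x,y)^2$. By \eqref{Qinf} and \eqref{Q4}, for $i\in\{k,j\}$,
$$|Q_i(x,\cdot)|_{\L^2}\lesssim2^{j/2},\qquad|Q_i(x,\cdot)|_{\L^4}\le\|Q_i\|_{2\to4}|Q_i(x,\cdot)|_{\L^2}\lesssim2^jE^{-1/12}.$$
Hence
$$\sup_x\int|Q_k(x,y)|\,Q_j(x,y)^2\d y\lesssim2^{5j/2}E^{-1/6}\le E^{-1/12},$$
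and the same holds with $k$ and $j$ exchanged. Schur's test yields $\sigma(\tilde X)^2\lesssim\tau^{-1}E^{-1/12}=E^{-1/24}$. By \eqref{NCK}, $\|X_2\|_{(p_j)}\lesssim\|M\|$. This proves \eqref{g3}.
\end{proof}

For $j>m$, define
$$\Theta^\eps_{kjl}=Q_k\big(\xi_\eps RQ_j\xi_\eps-\E[\xi_\eps RQ_j\xi_\eps]\big)Q_l .$$

\begin{lemme}\label{chaos}
There are random variables $K_\eps\ge1$, with $\sup_\eps\E K_\eps<\infty$, such that for all $E,J\in\N^*$,
$$\|Q_k\xi_\eps Q_j\|\le K_\eps\,j^{1/2}2^{j/2}\quad(k\le j),\qquad\|\Theta^\eps_{kjl}\|\le K_\eps\,j\,2^{(m-j)/2}\quad(m<j).$$
\end{lemme}

\begin{proof}
We first prove these bounds for the norm $\|\cdot\|_{(p_j)}$, with a universal constant in place of $K_\eps$. Since $\mathcal M_\eps$ is a contraction, we may replace $\xi_\eps$ by $\xi$. The first bound is then \eqref{g1} with $M=Q_j$.

For the second, write $p=p_j$ and $\mathcal B(\xi,\xi')=Q_k\xi RQ_j\xi'Q_l$. We use the standard decoupling identity
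$$\mathcal B(\xi,\xi)-\E\mathcal B(\xi,\xi)=\E'\mathcal B(\xi+\xi',\xi-\xi').$$
The pair $(\xi+\xi',\xi-\xi')$ has the law of $\sqrt2(\xi,\xi')$. By Jensen's inequality it is enough to bound $\|\mathcal B(\xi,\xi')\|_{(p)}$. We apply \eqref{g1}, conditionally on $\xi'$, to $M=RQ_j\xi'Q_l$. The first bound gives $\|M\|_{(p)}\lesssim j^{1/2}2^{-j/2}$, so it remains to show
\begin{equation}\label{Minf}
\big(\E\|M\|_{2\to\infty}^p\big)^{1/p}\lesssim j^{1/2}2^{(l-j)/2}.
\end{equation}

Let $f\in\Ran Q_j$. From $|f|_{\L^1}\lesssim|\langle x\rangle^2f|_{\L^2}\lesssim N_j|f|_{\L^2}$ we get $|f|_{\L^2}\lesssim N_j|f|_{\L^\infty}$. Hence $|\nabla f|_{\L^\infty}\lesssim|f|_{\W^{3,2}}\lesssim N_j^3|f|_{\L^\infty}$, and $|f|\ge\frac12|f|_{\L^\infty}$ on a disc of radius $cN_j^{-3}$. It follows that $|f|_{\L^\infty}\lesssim N_j^{6/p}|f|_{\L^p}\lesssim|f|_{\L^p}$.

Now $(Mh)(x)$ is the scalar product of $h$ with $Q_l(\xi'f_x)$, where $f_x=R^*Q_j(\cdot,x)$ satisfies $|f_x|_{\L^2}\le2^{-j}Q_j(x,x)^{1/2}$. By the previous paragraph, \eqref{g2} and \eqref{Qinf},
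\begin{align*}
\E\|M\|_{2\to\infty}^p&\le C^p\int\E|Q_l(\xi'f_x)|_{\L^2}^p\d x\le\big(Cj^{1/2}2^{l/2-j}\big)^p\int Q_j(x,x)^{p/2}\d x\\
&\le\big(Cj^{1/2}2^{(l-j)/2}\big)^pN_j^2 .
\end{align*}
Since $N_j^{2/p}=\e$, this is \eqref{Minf}.

Finally, let $K_\eps$ be the smallest admissible constant which is at least $1$. By Markov's inequality, for a large universal $C$ and $t\ge1$, each inequality of the lemma fails with constant $Ct$ with probability at most $(\e^2t)^{-p_j}\le N_j^{-4}t^{-2}$. Given $E$ and $j$, there are $O(j^3)$ choices of $J,k,l$. As $\sum_{E,j}j^3N_j^{-4}<\infty$, we obtain $\mathbb P(K_\eps>Ct)\lesssim t^{-2}$ uniformly in $\eps$.
\end{proof}

\subsection{The renormalization term}

We now show that $c_\eps$ compensates the expectations removed in $\Theta^\eps_{kjl}$. Define
$$D_m=RQ_{>m}-A_0^{-1}=\sum_nd_nP_n,\qquad d_n=\frac{\one_{|\mu_n-z|\ge2^{m+1}}}{\mu_n-z}-\frac1{\mu_n}.$$
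The terms with $\mu_n\le8N_m$ contribute $O(\log N_m)$ to $\sum|d_n|$, and the others satisfy $|d_n|\lesssim N_m\mu_n^{-2}$. By \eqref{KTb}, $D_m$ has a continuous kernel and
\begin{equation}\label{Dm}
|D_m(x,y)|\lesssim\log N_m .
\end{equation}
For low $m$ the logarithm is again too large. It is removed by the following lemma, proved in Appendix \ref{App}.

\begin{lemme}\label{diag}
If $m$ is low and $l\le m$, the multiplication operator by $D_m(x,x)$ satisfies $\|D_m(x,x)Q_l\|\lesssim m$.
\end{lemme}

\begin{lemme}\label{mean}
For each $z$ there is a deterministic $\eps(z)>0$ such that, for $\eps\le\eps(z)$ and all $k,l$,
$$\Big\|Q_k\Big(\sum_{j>m}\E[\xi_\eps RQ_j\xi_\eps]-c_\eps\Big)Q_l\Big\|\lesssim2^{m/4}.$$
The implicit constant is universal.
\end{lemme}

\begin{proof}
Let $\mathcal C_\eps$ and $G$ be the kernels of $\e^{-2\eps A_0}$ and $A_0^{-1}$. Domination by the Euclidean heat kernel and Mehler's formula give
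$$0\le\mathcal C_\eps(x,y)\le\frac{\e^{-|x-y|^2/8\eps}}{8\pi\eps},\qquad0\le G(x,y)\lesssim1+\log_+\frac1{|x-y|}.$$
The operator $\mathcal C_\eps\circ B:=\E[\xi_\eps B\xi_\eps]$ has kernel $\mathcal C_\eps(x,y)B(x,y)$, and it depends continuously on the bounded operator $B$.

Let $g_\eps=\E Y_\eps^2$. Using $\Delta Y_\eps=|x|^2Y_\eps-\xi_\eps$ to compute $\Delta g_\eps$, we find
$$c_\eps(x)=\int\mathcal C_\eps(x,y)G(x,y)\d y+b_\eps(x),\qquad b_\eps=\tfrac12\Delta g_\eps-|x|^2g_\eps .$$
By \eqref{mehler},
$$g_\eps(x)=\int_0^\infty\frac{t\,\e^{-|x|^2\tanh(t+2\eps)}}{2\pi\sinh(2t+4\eps)}\d t .$$
Hence $|x|^2g_\eps$ and $\Delta g_\eps$ are bounded uniformly in $\eps$, and so is $b_\eps$. The operator to be estimated is
$$Q_k\big(\mathcal C_\eps\circ D_m-\mathcal N_\eps-b_\eps\big)Q_l,\qquad\mathcal N_\eps=c_\eps-b_\eps-\mathcal C_\eps\circ A_0^{-1}.$$
By symmetry of the kernels,
$$0\le\langle\mathcal N_\eps f,f\rangle=\frac12\iint\mathcal C_\eps(x,y)G(x,y)|f(x)-f(y)|^2\d x\d y\lesssim\eps^{1/8}|f|_{\mathrm H^{1/4}}^2 ,$$
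where we used $|f(\cdot+h)-f|_{\L^2}\lesssim|h|^{1/4}|f|_{\mathrm H^{1/4}}$. Thus $\|Q_k\mathcal N_\eps Q_l\|\lesssim\eps^{1/8}N_m^{1/4}\lesssim2^{m/4}$ as soon as $\eps\le E^{-2}$.

If $m$ is high, Schur's test and \eqref{Dm} give $\|\mathcal C_\eps\circ D_m\|\lesssim m$. For fixed $z$ there remain finitely many pairs $(k,l)$, those with $m$ low. For each of them, the matrix $Q_k(\mathcal C_\eps\circ D_m)Q_l$ converges to $Q_kD_m(x,x)Q_l$ as $\eps\to0$, because the kernel of $D_m$ is bounded and continuous. Lemma \ref{diag} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{res}]
Let $(\eps_n)$ be given by Lemma \ref{approx} and set $K=\liminf K_{\eps_n}$. By Fatou's lemma, $\E K<\infty$. Fix $z$ and let $\eps\le\eps(z)$. We have $j^{1/2}2^{j/2}\lesssim2^{(1-\theta)j}$ and $\sum_{j>m}j2^{(m-j)/2}\lesssim2^{m/4}$. So Lemmas \ref{chaos} and \ref{mean} show that $V=\xi_\eps$ and $c=c_\eps$ satisfy the assumptions of Lemma \ref{det} with constant $C_\theta K_\eps$. Hence $\|(A_\eps-z)^{-1}-R\|\lesssim K_\eps\Lambda^{-1-\theta}$, and we let $\eps=\eps_n\to0$.
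\end{proof}

\section{Anderson-Gross-Pitaevskii equation}\label{Sec:AGP}

\subsection{The linear equation}

We fix a realization of the white noise for which Proposition \ref{res} holds.

\begin{proof}[Proof of \eqref{holder}]
It suffices to take $\theta\in(\frac13,\frac12)$. We first show that, for $E\in\N^*$ and dyadic $\Lambda\ge2$,
\begin{equation}\label{angle}
\|FF'\|\lesssim\Lambda^{-\theta},\qquad F=\one_{|A_0-E|\le\Lambda},\quad F'=\one_{|A-E|\ge2\Lambda}.
\end{equation}
Let $\varphi(\tau)=\frac{\tau-E}{\tau-z}=1+\frac{\ii\Lambda}{\tau-z}$. Proposition \ref{res} gives $\|\varphi(A)-\varphi(A_0)\|\lesssim\Lambda^{-\theta}$. Moreover $\|\varphi(A_0)F\|\le1/\sqrt2$, and the inverse $I$ of $\varphi(A)$ on $\Ran F'$ has norm at most $\sqrt5/2$. The identity
$$FF'=\varphi(A_0)F\cdot FF'\cdot IF'+F\big(\varphi(A)-\varphi(A_0)\big)IF'$$
proves \eqref{angle}, since $\sqrt5/(2\sqrt2)<1$.

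Let $U(t)=\e^{\ii tA_0}\e^{-\ii tA}$. Let $U_j=\phi_j*U$ be its Littlewood-Paley pieces in time, with $\widehat{\phi_j}$ supported in $2^{j-1}\le|\tau|\le2^{j+1}$ and $|\phi_j|_{\L^1}\lesssim1$. For $j\ge4$ set $\Lambda=2^{j-3}$. Let $F_n$ and $F'_n$ be the spectral projectors of $A_0$ and $A$ on $[n\Lambda,(n+1)\Lambda)$. Then
$$F_nU_j(t)F'_{n'}=\int\phi_j(t-s)\,\e^{\ii sA_0}F_nF'_{n'}\e^{-\ii sA}\d s .$$
Testing against eigenfunctions shows that this vanishes unless $n\ge0$ and $4\le|n-n'|\le16$. In that case \eqref{angle}, with $E=(n+1)\Lambda$, bounds its norm by $C\Lambda^{-\theta}$. For fixed $n-n'$, these blocks have orthogonal ranges and orthogonal initial spaces. Hence $\sup_t\|U_j(t)\|\lesssim2^{-j\theta}$.

Since $\|U(t)\|=1$, the Littlewood-Paley characterization of $\mathcal C^\theta(\R)$ shows that the functions $t\mapsto\langle U(t)f,g\rangle$ are bounded in $\mathcal C^\theta$, uniformly over unit vectors $f,g$. Therefore
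\begin{equation}\label{U}
\|U(t)-U(s)\|\lesssim|t-s|^\theta ,
\end{equation}
and $s=0$ gives \eqref{holder}.
\end{proof}

\subsection{Strichartz inequalities}

\begin{lemme}\label{diff}
Let $\xi$ be as above, let $(p,r)$ be admissible with $p<\infty$, and let $\frac1p<\theta<\frac12$. For $0<T\le1$,
$$|(\e^{-\ii tA}-\e^{-\ii tA_0})u|_{\L^p_{(0,T)}\L^r}\lesssim T^\theta|u|_{\L^2}.$$
\end{lemme}

\begin{proof}
For $t\in[0,T)$ let $v_n(t)=U(2^{-n}T\lfloor2^nt/T\rfloor)u$. Then $v_0=u$, and $\e^{-\ii tA_0}v_n(t)\to\e^{-\ii tA}u$ uniformly in $\L^2$. The function $v_{n+1}-v_n$ is constant on each of $2^{n+1}$ intervals, and by \eqref{U} its $\L^2$ norm is $O((2^{-n}T)^\theta|u|_{\L^2})$. Applying \eqref{Str0} on each interval gives
$$|\e^{-\ii tA_0}(v_{n+1}-v_n)|_{\L^p_{(0,T)}\L^r}\lesssim2^{n/p}(2^{-n}T)^\theta|u|_{\L^2},$$
which is summable in $n$.
\end{proof}

The following reductions apply to any $\Xi$ satisfying \eqref{Xi}. By \eqref{equiv}, the group $\e^{-\ii tA}$ is bounded on $\D^{\alpha,2}$. This settles the case $p=\infty$ of the upper bounds and lets us work on the time interval $(0,1)$.

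Let $N_0$ be a large dyadic number. For dyadic $N\ge N_0$ let $\Pi_N=\one_{(-\infty,N^2]}(A)$. Decompose $u=\sum_{N\ge N_0}u_N$ with $u_{N_0}=\Pi_{N_0}u$ and $u_N=(\Pi_N-\Pi_{N/2})u$ for $N>N_0$. By \eqref{equiv}, $|u|_{\D^{\alpha,2}}^2\approx\sum N^{2\alpha}|u_N|_{\L^2}^2$. Let $\mathfrak c_N$ be the norm of $\e^{-\ii tA}\Pi_N$ from $\L^2$ to $\L^p_{(0,1)}\L^r$. It is finite, since $\Ran\Pi_N$ is a finite-dimensional subspace of $\D^{1,2}\subset\L^r$. Writing $\Pi_Nu=(A+N^2)^{-1}\Pi_N(A+N^2)\Pi_Nu$ and using Lemma \ref{ell}, we obtain
\begin{equation}\label{loc}
|\e^{-\ii tA}\Pi_Nu|_{\L^p_{(0,1)}\D^{\beta,r}}\lesssim\mathfrak c_NN^\beta|u|_{\L^2},\qquad0\le\beta\le2-\kappa .
\end{equation}

\begin{proof}[Proof of \eqref{lossless}]
Since $p>2$, Lemma \ref{diff} applies with some $\theta$. Together with \eqref{Str0} it gives the case $\alpha=0$, and hence $\mathfrak c_N\lesssim1$.

Let $0<\alpha<2$ and choose $\kappa$ and $\beta$ with $\alpha<\beta\le2-\kappa$. By \eqref{mult} and \eqref{loc}, used with the exponents $0$ and $\beta$,
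$$M^\alpha|\Psi_M(\rho^{-1}\e^{-\ii tA}u)|_{\L^p\L^r}\lesssim\sum_N\min\Big(\Big(\frac MN\Big)^\alpha,\Big(\frac NM\Big)^{\beta-\alpha}\Big)N^\alpha|u_N|_{\L^2}.$$
The $\ell^2_M$ norm of the right-hand side is $O(|u|_{\D^{\alpha,2}})$. We conclude by \eqref{LP} and Minkowski's inequality, as $p\ge2$. This completes the proof of Theorem \ref{Th1}.
\end{proof}

\begin{rem}
There is no gain of derivative in \eqref{lossless}. Indeed, $f_N=N\e^{-N^2|x|^2/2}$ tends to $0$ in $\W^{-\sigma,2}$ for every $\sigma>0$, while Lemma \ref{diff} with $T=N^{-2}$ shows that $|\e^{-\ii tA}f_N|_{\L^p\L^r}$ stays bounded from below. Also, \eqref{holder} fails for $\theta>\frac12$. Otherwise $h=\e^{-|x|^2/2}$ would satisfy $\int_0^1t^{-2}|\e^{-\ii tA}h-h|_{\L^2}^2\d t<\infty$ and would belong to $\D^{1,2}$, which contains no nonzero smooth function \cite[Section 3.1]{M2}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{Th2}]
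\emph{Upper bound.} Let $p<\infty$, $|u|_{\L^2}=1$ and $v(t)=\rho^{-1}\e^{-\ii tA}\Pi_Nu$. By \eqref{gauge} and \eqref{equiv}, $\ii\partial_tv=A_0v-\mathcal Pv$ and $|v(t)|_{\W^{\beta,2}}\lesssim N^\beta$ for $0\le\beta\le2-\kappa$. Let $M\ge N$ be dyadic. By \eqref{tame} with $r=2$,
$$|S_M\mathcal Pv(t)|_{\L^2}\lesssim N^{1+s}M^{2/q}+N^{1+2/q}M^s\lesssim M^{1+\kappa'}.$$
Duhamel's formula and \eqref{Str0} give $|S_Mv|_{\L^p_I\L^r}\lesssim1$ on every interval $I$ of length $M^{-1-\kappa'}$. Summing over such intervals, $|S_Mv|_{\L^p_{(0,1)}\L^r}\lesssim M^{(1+\kappa')/p}$. On the other hand, \eqref{mult} and \eqref{loc} with $\beta=1$ give $|(1-S_M)v|_{\L^p_{(0,1)}\L^r}\lesssim\mathfrak c_NN/M$. Thus
$$\mathfrak c_N\le CM^{\frac{1+\kappa'}p}+C\frac NM\,\mathfrak c_N .$$
Taking for $M$ a large fixed multiple of $N$ yields $\mathfrak c_N\lesssim N^{(1+\kappa')/p}$. Since $\kappa'<\kappa$, summing \eqref{loc} with $\beta=\alpha$ over the pieces $u_N$ proves the first claim.

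\emph{Lower bound.} We place narrow wells far from the origin. Choose $a,s,q$ and $\eta>0$ with
$$\max(1,p\sigma)<a,\qquad a-1+4\eta<s,\qquad s+\tfrac2q<\kappa .$$
In particular $a<\frac32$. Let $\zeta$ be a smooth real function supported in the unit disc and equal to $1$ on the disc of radius $\frac12$. For dyadic $N\ge4$ let $x_N=(N,0)$ and
\begin{gather*}
V_N(x)=\zeta\big(N^{a/2-\eta}(x-x_N)\big)\big(|x|^2-N^2-N^{2a}|x-x_N|^2\big),\\
Y_N=|x|^{-2}\big(V_N+\Delta(|x|^{-2}V_N)\big),\qquad Z_N=|\nabla Y_N|^2+V_N-A_0Y_N .
\end{gather*}
These functions are supported in the unit disc centered at $x_N$, and the discs are disjoint. We have $|\partial^\beta V_N|\lesssim N^{a+2\eta+a|\beta|/2}$ and $V_N-A_0Y_N=\Delta(|x|^{-2}\Delta(|x|^{-2}V_N))$. Hence
$$|Y_N|\lesssim N^{a-2+2\eta},\qquad|\nabla Y_N|\lesssim N^{\frac{3a}2-2+2\eta},\qquad|Z_N|\lesssim N^{3a-4+4\eta}\le N^{a-1+4\eta}.$$
By interpolation between $\L^q$ and $\W^{1,q}$ for $Y_N$, and by $|Z_N|_{\W^{-s,q}}\lesssim|\langle x\rangle^{-s}Z_N|_{\L^q}$, we get
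$$|Y_N|_{\W^{1-s,q}}+|Z_N|_{\W^{-s,q}}\lesssim N^{a-1+4\eta-s}.$$
So $\Xi=\sum_N(Y_N,Z_N)$ is smooth and satisfies \eqref{Xi}. By \eqref{smooth}, $A=A_0-\sum_NV_N$ on $\mathcal C_c^\infty$.

Where $N^{a/2-\eta}|x-x_N|\le\frac12$, this operator equals $-\Delta+N^2+N^{2a}|x-x_N|^2$. Therefore
$$f_N=\zeta\big(2N^{a/2-\eta}(x-x_N)\big)N^{a/2}\e^{-N^a|x-x_N|^2/2}$$
satisfies $|f_N|_{\L^2}\approx1$ and $|(A-N^2-2N^a)f_N|_{\L^2}\to0$. Consequently $|\langle\e^{-\ii tA}f_N,f_N\rangle|\gtrsim1$ for $|t|\le T$ and $N$ large. H\"older's inequality gives
$$|\e^{-\ii tA}f_N|_{\L^r}\gtrsim|f_N|_{\L^{r'}}^{-1}\gtrsim N^{a/p}.$$
But $|f_N|_{\D^{\sigma,2}}\lesssim N^\sigma$ by \eqref{equiv}, and $\sigma<a/p$.
\end{proof}

\subsection{The nonlinear equation}

\begin{proof}[Proof of Theorem \ref{Th3}]
\emph{Local theory.} Let $\mathcal F(u)=|u|^{2\gamma}u$ and $b=2\gamma p$. On a time interval of length at most one, set $X=\L^p\W^{\alpha,r}$ and $S=\L^p\L^b$. We have $\frac1r-\frac1b=\frac12(1-\frac1\gamma)$, so $X\subset S$. We also have $\frac12=\frac1r+\frac{2\gamma}b$. Since $\mathcal F$ is a polynomial of degree $p$, iterating \eqref{KP} gives
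\begin{gather}
|\mathcal F(u)|_{\L^1\W^{\alpha,2}}\lesssim|u|_S^{2\gamma}|u|_X,\label{NL}\\
|\mathcal F(u)-\mathcal F(v)|_{\L^1\W^{\alpha,2}}\lesssim(|u|_S+|v|_S)^{2\gamma-1}(|u|_X+|v|_X)|u-v|_X .\notag
\end{gather}
By \eqref{lossless} and Minkowski's inequality, $|\e^{-\ii tA}u_0|_X\le C|u_0|_{\W^{\alpha,2}}$, and the Duhamel operator maps $\L^1\W^{\alpha,2}$ to $X\cap\mathcal C\W^{\alpha,2}$.

Let $a=1+|u_0|_{\W^{\alpha,2}}$ and $\eta=c/a$ with $c$ small. Choose $T\le1$ such that $|\e^{-\ii tA}u_0|_{S}\le\eta$ on $(0,T)$. Since $\eta^{2\gamma-1}a\le c$, the map
$$u\longmapsto\e^{-\ii tA}u_0+\ii\lambda\int_0^t\e^{-\ii(t-s)A}\mathcal F(u(s))\d s$$
is a contraction, for the norm of $X$, on $\{|u|_X\le2Ca,\ |u|_S\le2\eta\}$. This gives existence. The same estimates give uniqueness and Lipschitz dependence on the data on short intervals, hence continuous dependence on compact ones. The function $\e^{\ii tA}u(t)$ is absolutely continuous in $\L^2$, with derivative $\ii\lambda\e^{\ii tA}\mathcal F(u)$. Since $\int\mathcal F(u)\bar u$ is real, the mass is conserved.

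If $\alpha>1-\frac1\gamma$, there is an admissible pair $(\tilde p,\tilde r)$ with $\tilde p>p$ and $\W^{\alpha,\tilde r}\subset\L^b$. Then $|\e^{-\ii tA}u_0|_S\lesssim T^{1/p-1/\tilde p}a$, which gives the lower bound on $T_+$.

Suppose that $T_+<\infty$ and that $|u|_S$ is finite up to $T_+$. Then $|u|_S$ is small on some $(t_0,T_+)$, and \eqref{NL} shows that $|u|_X$ is finite there. So $\mathcal F(u)\in\L^1\W^{\alpha,2}$, the solution has a limit in $\W^{\alpha,2}$ at $T_+$, and it extends. This is a contradiction.

\emph{Global theory.} Let $\gamma=1$, so that $S=\L^3\L^6$, and assume $\lambda|u_0|_{\L^2}^2<|\mathcal Q|_{\L^2}^2$. By Dodson's theorems \cite{D1,D2}, the solution $w$ of $\ii\partial_tw+\Delta w+\lambda|w|^2w=0$ with $w(0)=u_0$ is global. Its $\L^4(\R\times\R^2)$ norm, and hence its $\L^3\L^6$ norm, is bounded in terms of $\lambda$ and $|u_0|_{\L^2}$ only. The lens transform (see \cite{Tao})
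$$\tilde u(t,x)=\frac{\e^{-\frac\ii2|x|^2\tan2t}}{\cos2t}\,w\Big(\frac{\tan2t}2,\frac x{\cos2t}\Big)$$
solves $\ii\partial_t\tilde u+H\tilde u+\lambda\mathcal F(\tilde u)=0$ on $[0,\frac12]$ with $\tilde u(0)=u_0$. It preserves admissible norms, so $|\tilde u|_S\le B=B(\lambda,|u_0|_{\L^2})$ on this interval.

Let $T\le\frac12$, and let $d(t)=|u-\tilde u|_{\L^3_{(0,t)}\L^6}$ for $t<\min(T,T_+)$. With $\mathcal E(t)=\e^{-\ii tA}-\e^{-\ii tA_0}$,
$$u(t)-\tilde u(t)=\mathcal E(t)u_0+\ii\lambda\int_0^t\mathcal E(t-s)\mathcal F(\tilde u)\d s+\ii\lambda\int_0^t\e^{-\ii(t-s)A}\big(\mathcal F(u)-\mathcal F(\tilde u)\big)\d s .$$
We have $|\mathcal F(\tilde u)|_{\L^1\L^2}\le B^3$. Lemma \ref{diff} with $\theta=\frac25$, Theorem \ref{Th1} and Minkowski's inequality give
$$d(t)\le C_1T^{2/5}+C\int_0^t|\tilde u|_{\L^6}^2|u-\tilde u|_{\L^6}\d s+Cd(t)^3 .$$
Here and below, constants depend only on $\Xi$, $\lambda$ and $|u_0|_{\L^2}$. Cut $(0,T)$ into a bounded number of intervals $(t_i,t_{i+1})$ on which $C|\tilde u|_S^2\le\frac14$. As long as $Cd(t)^2\le\frac14$, we get on such an interval
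$$d(t)\le2C_1T^{2/5}+2CB^2d(t_i),$$
and so $d(t)\le C_2T^{2/5}$ by induction on $i$. Fix $T$ with $CC_2^2T^{4/5}<\frac14$. By continuity of $d$, this bound holds for all $t<\min(T,T_+)$. The blow-up criterion then gives $T_+>T$. Since $T$ depends on $u_0$ only through its conserved mass, iteration gives $T_+=\infty$.
\end{proof}

\begin{rem}
For a general $\Xi$ satisfying \eqref{Xi}, Theorem \ref{Th2} and Sobolev embedding give $|\e^{-\ii tA}u|_{\L^p\L^\infty}\lesssim|u|_{\W^{\alpha,2}}$ when $p>2$ and $1-\frac{1-\kappa}p<\alpha<1-\kappa$. With $p>2\gamma$ and \eqref{KP}, the usual contraction in $\mathcal C\W^{\alpha,2}\cap\L^p\L^\infty$ applies. This lowers the threshold $1-\frac1{2\gamma}+\kappa$ of \cite[Theorem 1.2]{M2} to $1-\frac{1-\kappa}{2\gamma}$.
\end{rem}

\appendix
\section{The diagonal of the Green function}\label{App}

\begin{proof}[Proof of Lemma \ref{diag}]
Recall that $\Lambda\le2^m\le E^{1/30}$; in particular $E\ge2^{30}$. Write $y=|x|^2$ and
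$$\nu(\tau)=\int_0^{1/2}(1-2t)\sin(t\tau)\d t=\frac1\tau-\frac{2\sin(\tau/2)}{\tau^2}.$$
We claim that
$$\sum_n|d_n-\nu(\mu_n-E)+\nu(\mu_n)|\lesssim m .$$
Indeed, $\nu(\mu_n)-\mu_n^{-1}$ is summable. The terms $|\nu(\mu_n-E)|\lesssim\langle\mu_n-E\rangle^{-1}$ with $|\mu_n-z|<2^{m+1}$ add up to $O(m)$. For the remaining $n$, one has $|\mu_n-E|\ge2^m$ and $|(\mu_n-z)^{-1}-\nu(\mu_n-E)|\lesssim\Lambda|\mu_n-E|^{-2}$, whose sum is $O(1)$.

By \eqref{KTb} it follows that $D_m(x,x)=\Phi(x)+O(m)$, where
$$\Phi(x)=\sum_n\big(\nu(\mu_n-E)-\nu(\mu_n)\big)P_n(x,x).$$
This series converges absolutely. Insert a factor $\e^{-\eta\mu_n}$ and use $\sin(t(\mu-E))-\sin(t\mu)=-\operatorname{Im}[(\e^{\ii tE}-1)\e^{-\ii t\mu}]$, together with \eqref{mehler} at time $\eta+\ii t$. The right-hand side of \eqref{mehler} is then $O(1/t)$ uniformly in $\eta$, and $|\e^{\ii tE}-1|\le tE$. Dominated convergence as $\eta\to0$ gives
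$$\Phi(x)=\frac1{2\pi}\int_0^{1/2}\frac{1-2t}{\sin2t}\big[\cos(Et-y\tan t)-\cos(y\tan t)\big]\d t .$$
The range $t\le1/E$ contributes $O(1)$, and $\frac{1-2t}{\sin2t}=\frac1{2t}+O(1)$. Hence
$$|\Phi(x)|\lesssim1+\sum_{E'\in\{0,E\}}\Big|\int_{1/E}^{1/2}\e^{\ii(E't-y\tan t)}\frac{\d t}t\Big| .$$

Let $E^{-1/4}\le\delta\le\frac12$, and assume that $y\ge\delta E$ and $|y-E|\ge\delta E$. The derivative $E'-y-y\tan^2t$ of the phase is monotone. Its modulus is at least $\delta E/2$ on $[0,\delta/2]$: this is clear unless $E'=E>y$, and in that case $y\tan^2t\le\delta^2E$. By van der Corput's lemma, the range $[\frac1{\delta E},\frac\delta2]$ contributes $O(1)$. The two remaining ranges contribute $O(\log\frac1\delta)$. So $|D_m(x,x)|\lesssim m+\log\frac1\delta$ for such $x$.

For $1\le i\le i_*=\lfloor\frac14\log_2E\rfloor$, consider the decreasing sets
$$B_i=\{y\le2^{-i}E\}\cup\{|y-E|\le2^{-i}E\}.$$
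Using the previous bound outside $B_{i_*}$ and \eqref{Dm} on $B_{i_*}$, we obtain
$$|D_m(x,x)|\lesssim m+\sum_{i=1}^{i_*}\one_{B_i}(x).$$
Each $P_n$ occurring in $Q_l$ has $|\mu_n-E|\le2E^{1/30}\le2^{-i}E$. Lemma \ref{noncon} with $\delta=C2^{-i}$ therefore gives $\|\one_{B_i}P_n\|\lesssim2^{-i/4}$. There are $O(2^m)$ such projectors, so by Cauchy-Schwarz
$$\|D_m(x,x)Q_l\|\lesssim m+\sum_{i\ge1}\min\big(1,2^{m/2-i/4}\big)\lesssim m .\qedhere$$
\end{proof}

\end{document}
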